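\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}

\newcommand{\pr}{\noindent{\bf Proof}. }
\newcommand{\re}{\noindent{\bf Remark}. }
\newcommand{\res}{\noindent{\bf Remarks}. }
\newcommand{\eop}{\hfill$\Box$\bigskip}

\newcommand{\pa}{\partial}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\al}{\alpha}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cN}{{\cal N}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}

\begin{document}

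\title{Sewing and the nuclearity condition for $P(\phi)_2$ quantum fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $P(\phi)_2$ quantum field theories in infinite volume satisfy the
nuclearity condition of Buchholz and Wichmann, and also the stronger condition of
Buchholz and Porrmann. The polynomial and the coupling are arbitrary, and no mass gap
is assumed. For a region of radius $R\geq1$ and small inverse temperature $\beta$,
the logarithm of the nuclearity index lies between two constant multiples of
$R/\beta$. The proof uses the Markov property to write the insertion of a local
observable as a product of Euclidean amplitudes, most of which are Hilbert-Schmidt.
\end{abstract}

\section{Introduction}

A quantum field theory should have few states that are both localized and of bounded
energy. Haag and Swieca \cite{HaSw65} stated this as a compactness condition.
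Buchholz and Wichmann \cite{BuWi86} made it quantitative. The map
$A \to e^{-\beta H}A\Om$, where $A$ runs over the observables of a bounded region,
should be nuclear, and its nuclear norm should grow no faster than the partition
function of a gas in a box. From this hypothesis the general theory obtains the split
property \cite{BuWi86}, \cite{BDF87}, thermal states \cite{BuJu89}, and bounds on
entanglement \cite{HoSa18}.

The condition is known for free fields \cite{BuWi86}, \cite{BuJa87}, \cite{BuPo90},
and for chiral conformal theories with a trace class condition \cite{BDL07}. A modular
variant holds in certain models built from a factorizing S-matrix \cite{Lec08},
\cite{AlLe17}. For the interacting models of constructive field theory it has to our
knowledge remained open, even for $\phi^4_2$ at weak coupling. The closest results
are the local Fock property of Glimm and Jaffe \cite{GJ70b} and the qualitative
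consequences drawn from it by Driessler \cite{Dri79}. In this paper we prove the
condition for $P(\phi)_2$ at every coupling. The bound is $e^{CR/\beta}$, as for the
Stefan-Boltzmann law in one space dimension, and we show that this order is exact.

The idea comes from Dimock's work on the free field on the sphere \cite{Dim07}. There
the Markov property reduces whatever is inserted in a disc to a function of the field
on its boundary. Conditional expectation across an annulus is then both
hypercontractive and Hilbert-Schmidt, so amplitudes are bounded, and become trace
class after sewing. Amplitudes and sewing for $P(\phi)_2$ on compact surfaces were
developed by Pickrell \cite{Pic08} and Lin \cite{Lin24}.

To reach nuclearity we need three further things. The insertion in the disc must be
an arbitrary bounded local operator, which is not a function of the Euclidean field.
The amplitude of a thin interacting annulus must be estimated sharply, since the rate
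comes from sewing many of these together. Finally the amplitude of the exterior must
be bounded uniformly in the volume. Precise definitions and a list of the results
are in section \ref{problem}.

\section{Preliminaries}

\subsection{fields}

General references for this section are \cite{Si74}, \cite{GJ87}. Points of $\bbR^2$
are $z=(x,t)$, and units are chosen so that the bare mass is $1$. Let $H^{+1}$ be the
real Sobolev space with norm $\|\xi\|^2_{+1}=\int (|\nabla \xi|^2+\xi^2)$, and let
$H^{-1}$ be its dual. The free field is the centered Gaussian family $\phi(u)$,
$u\in H^{-1}$, with covariance $(1-\De)^{-1}$. The measure is $\mu$, expectations are
$\lb\cdots\rb$, and $\|\cdot\|_q$ is the norm of $L^q(\mu)$.

For a closed set $\La$ let $\Sigma_\La$ be the $\sigma$-algebra generated by the
$\phi(u)$ with $u$ supported in $\La$, and let $\cE_\La$ be the conditional
expectation. Nelson's Markov property \cite{Nel73} says that for $U$ open
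\begin{equation}
\cE_{U^c}\,\cE_{\overline U}=\cE_{\pa U}.
\end{equation}
We use it for half planes and for the discs $D_r=\{|z|\leq r\}$. We put
$D'_r=\{|z|\geq r\}$ and $\cH_r=L^2(\Sigma_{\pa D_r})$.

Fix a real polynomial $P$ which is bounded below. We may assume $P(0)=0$. Throughout,
$C$ and $c$ are positive constants which depend only on $P$ and may change from line
to line. For a bounded Borel set $\La$ let
\begin{equation}
V(\La)=\int_\La :P(\phi(z)):\,dz.
\end{equation}
This is additive in $\La$ and $\Sigma_{\overline\La}$ measurable. Nelson's estimate
gives doubly exponential decay for its negative tail (\cite{Si74}, chapter V). We
need only the following weak form: if $\La$ lies in a unit square then
\begin{equation}\label{nelson}
\mu(V(\La)<-s)\leq Ce^{-s^2}\qquad s\geq0.
\end{equation}

\subsection{Hamiltonians and local algebras}

Fock space is $\cF=L^2(\Sigma_{\{t=0\}})$, and $\cE_0$ is the projection onto it. The
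time zero field $\phi_0(f)=\phi(f\otimes\de)$ has variance $\frac12(f,\nu^{-1}f)$,
where $\nu=(1-\pa_x^2)^{1/2}$. For real $g\in C_c^\infty(\bbR)$ the unitary
$e^{i\pi(g)}$ sends $\Psi(\phi_0)$ to $\Psi(\phi_0+g)$ times the square root of the
Radon-Nikodym derivative. The Weyl operators $W(f,g)=e^{i\phi_0(f)}e^{i\pi(g)}$ satisfy
\begin{equation}\label{weyl}
W(f,g)W(f',g')=e^{i(f',g)}W(f+f',g+g').
\end{equation}
For a bounded open interval $I$ let $\cA(I)$ be the von Neumann algebra generated by
the $W(f,g)$ with real $f,g\in C_c^\infty(I)$. It is a factor \cite{Ara64}, and it is
the algebra of observables of the double cone with base $I$.

For a compact interval $J$ of length $|J|$ the Hamiltonian is $H_J=H_0+V_J$, where
$V_J=\int_J:P(\phi_0(x)):dx$. It is essentially self-adjoint on $D(H_0)\cap D(V_J)$
and has a unique normalized ground state $\Om_J>0$. The ground state energy satisfies
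$E_J\leq(1,H_J1)=0$. We write $\hat H_J=H_J-E_J$ and $\om_J(A)=(\Om_J,A\Om_J)$. If
$\Psi^{(t)}$ is the translate of $\Psi\in\cF$ to time $t$, the Feynman-Kac-Nelson
formula reads
\begin{equation}\label{fkn}
e^{-bH_J}\Psi=\cE_0\big(e^{-V(J\times[0,b])}\Psi^{(b)}\big)
=\cE_0\big(e^{-V(J\times[-b,0])}\Psi^{(-b)}\big).
\end{equation}

The dynamics has finite propagation speed \cite{Seg67}, \cite{GJ70a}. Let $I'$ be the
interval $I$ enlarged by $|t|+1$ at each end. For $A\in\cA(I)$ the operator
$\al^J_t(A)=e^{itH_J}Ae^{-itH_J}$ lies in $\cA(I')$ and is the same for all
$J\supset I'$. This common value is denoted $\al_t(A)$.

\subsection{the problem}\label{problem}

Let $\om_n$ be a finite convex combination of states $\om_J$ with $J\supset[-n,n]$.
We call $\om$ a \textit{vacuum} if for some such sequence $\om_n(A)\to\om(A)$ for all
local $A$. This is the construction of Glimm and Jaffe \cite{GJ70b}, with sharp
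cutoffs. Averaging over translates gives translation invariant vacua, and at weak
coupling one obtains the Wightman theory of \cite{GJS74}.

Let $(\cH,\pi_\om,\Om)$ be the GNS representation of a vacuum. It is locally normal,
and $\al_t$ is implemented by a Hamiltonian $H\geq0$ with $H\Om=0$. (These facts are
reproved in lemma \ref{limit}.) Since $\cA(I)$ is a factor, $\pi_\om$ is isometric on
it. For $\beta>0$ and $A\in\cA(I)$ define
\begin{equation}
\Theta_{\beta,I}(A)=e^{-\beta H}\pi_\om(A)\Om,\qquad
\Pi_{\beta,I}(A)=e^{-\beta H}\pi_\om(A)e^{-\beta H}.
\end{equation}
These take values in $\cH$ and in the bounded operators on $\cH$. For $0<p\leq1$ a
linear map $\Pi$ between Banach spaces is \textit{$p$-nuclear} if
\begin{equation}
\|\Pi\|_p^p=\inf\sum_i\|\ell_i\|^p\|B_i\|^p
\end{equation}
is finite. The infimum is over representations $\Pi(A)=\sum_i\ell_i(A)B_i$ with
bounded linear functionals $\ell_i$. For $p=1$ we say nuclear. Clearly
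$\|\Theta_{\beta,I}\|_p\leq\|\Pi_{\beta,I}\|_p$.

Let $I$ have length $2R$ with $R\geq1$. The questions are these:
\begin{enumerate}
\item Is $\Theta_{\beta,I}$ nuclear, with
$\log\|\Theta_{\beta,I}\|_1\leq CR\beta^{-n}$ for some $n$ and small $\beta$? This is
the condition of Buchholz and Wichmann \cite{BuWi86}, \cite{BuJu89}.
\item Is $\Pi_{\beta,I}$ $p$-nuclear for all $p>0$? This is the stronger condition of
Buchholz and Porrmann \cite{BuPo90}.
\item What is the true order of growth as $\beta\to0$?
\end{enumerate}
Theorem \ref{main} answers the first two in the affirmative, with $n=1$. Theorem
\ref{lower} shows that the order is exactly $R/\beta$. A translate of a vacuum is a
vacuum, so from now on we take $I=(-R,R)$.

\section{Finite volume}

\subsection{separation estimates}

We begin with a hypercontractive bound for any number of separated sets. The cutoff
argument is the one of Stein, as used in \cite{Si74} and \cite{Dim07}. A fixed large
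distance takes the place of the large mass in \cite{Dim07}.

\begin{lem}\label{sep}
Let $\La_1,\dots,\La_N$ be closed sets at mutual distances at least $25$, and let
$F_i$ be $\Sigma_{\La_i}$ measurable. Then for $q\geq1$
\begin{equation}
\Big\|\prod_iF_i\Big\|_q\leq\prod_i\|F_i\|_{10q/9}.
\end{equation}
\end{lem}

\pr Choose Lipschitz functions $0\leq\zeta_i\leq1$ with disjoint supports, with
$\zeta_i=1$ near $\La_i$ and $|\nabla\zeta_i|\leq1/10$. For $\xi\in H^{+1}$
\begin{equation}
\sum_i\|\zeta_i\xi\|_{+1}^2\leq\int\big(|\nabla\xi|+\tfrac1{10}|\xi|\big)^2+\xi^2
\leq\tfrac{10}9\|\xi\|^2_{+1}.
\end{equation}
If $u_i\in H^{-1}$ is supported in $\La_i$ then $u_i(\xi)=u_i(\zeta_i\xi)$. The
Schwarz inequality therefore gives
$\|\sum_iu_i\|_{-1}^2\leq\frac{10}9\sum_i\|u_i\|^2_{-1}$.

Now we quote theorem 1 of \cite{CDP15}. Let $X_1,\dots,X_N$ be centered jointly
Gaussian vectors whose covariance matrix is at most $p$ times its block diagonal part.
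Then $\lb\prod_i f_i(X_i)\rb\leq\prod_i\|f_i(X_i)\|_p$ for all $f_i\geq0$. With
$p=10/9$ and $f_i=|F_i|^q$ this is the claim when each $F_i$ depends on finitely many
fields. Martingale convergence gives it for bounded $F_i$, and monotone convergence
gives it in general. \eop

\begin{lem}\label{stab}
If $\La$ meets $n(\La)$ squares of the unit lattice, then for $q\geq1$
\begin{equation}
\|e^{-V(\La)}\|_q\leq e^{Cq\,n(\La)}.
\end{equation}
\end{lem}

\pr For one square (\ref{nelson}) gives $\lb e^{-qV(\La)}\rb\leq e^{Cq^2}$. In general
sort the squares into $26^2$ classes by their position modulo $26$. Apply H\"older's
inequality between the classes and lemma \ref{sep} within each class. \eop

The next bound is due to Guerra, Rosen, and Simon \cite{GRS72}, \cite{GRS73}. We
include the short proof.

\begin{lem}\label{energy}
For all $J$ and all $\tau\geq1$ we have $\tau E_J-|J|E_{[0,\tau]}\leq C\tau$.
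\end{lem}

\pr Let $\Psi=\Om_{[0,\tau]}$. By (\ref{fkn}), H\"older's inequality with exponents
$9/8$ and $9$, and lemmas \ref{sep} and \ref{stab},
\begin{equation}
1\leq e^{-25E_{[0,\tau]}}=\lb\Psi^{(25)}\Psi\, e^{-V([0,\tau]\times[0,25])}\rb
\leq e^{C\tau}\|\Psi\|^2_{5/4}\leq e^{C\tau}\|\Psi\|_1^{6/5}.
\end{equation}
Thus $(1,\Psi)\geq e^{-C\tau}$. Exchanging space and time gives
\begin{equation}
e^{-\tau E_J}\geq(1,e^{-\tau H_J}1)=(1,e^{-|J|H_{[0,\tau]}}1)
\geq(1,\Psi)^2e^{-|J|E_{[0,\tau]}},
\end{equation}
and the result follows. \eop

\subsection{the disc amplitude}

Let $L=R+d$, where $d\geq25$ is an absolute constant fixed in lemma \ref{harm}. Our
aim is to replace an operator $A\in\cA(I)$, together with the interaction in $D_L$, by
a vector in $\cH_L$.

Split the field as $\phi=X+h$ with $h=\cE_{D'_L}\phi$. Then $X$ is independent of
$\Sigma_{D'_L}$ and has covariance $(1-\De)^{-1}$ with Dirichlet conditions on
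$\pa D_L$. Inside the disc $h$ is smooth and $(1-\De)h=0$. Define a Gaussian vector in
$L^2(\bbR)$ by
\begin{equation}
\eta(x)=1_I(x)\,\pa_th(x,0).
\end{equation}

\begin{lem}\label{harm}
For $d$ large enough, and all $R\geq1$, we have $\lb e^{16\|\eta\|^2}\rb\leq e^{CR}$.
\end{lem}

\pr The Cameron-Martin space of $h$ consists of the $\xi\in H^{+1}$ with $(1-\De)\xi=0$
inside $D_L$. The covariance of $\eta$ is $\Ga=BB^*$, where
$B\xi=1_I\,\pa_t\xi(\cdot,0)$ on this space. Interior elliptic estimates give
\begin{equation}
|\pa_t\xi(z)|^2\leq C\int_{|z'-z|<1}\xi(z')^2dz'\qquad z\in D_R
\end{equation}
with an absolute constant. Hence $\Tr\Ga\leq CR$, and
$\|B\xi\|^2\leq C\int_{D_{R+1}}\xi^2$.

Let $\chi$ equal $1$ on $D_{R+1}$ and vanish on $D'_L$, with
$|\nabla\chi|\leq(d-1)^{-1}$. Testing the equation for $\xi$ against $\chi^2\xi$ gives
$\|\chi\xi\|_{+1}^2=\int|\nabla\chi|^2\xi^2$. So $\|\Ga\|\leq C(d-1)^{-2}$, and we fix
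$d$ so that $\|\Ga\|\leq1/64$. Then
$\lb e^{16\|\eta\|^2}\rb=\det(1-32\Ga)^{-1/2}\leq e^{32\Tr\Ga}$. \eop

Next we give a Euclidean formula for the Weyl operators. It shifts the field on one
side of a line, a device familiar from soliton fields \cite{FrMa87}. What matters here
is that the formula is local, so it is the same for $\phi$ and for $X$.

Let $Y$ stand for either $\phi$ or $X$, and put $Y_0(f)=Y(f\otimes\de)$. Let $\cD_Y$
be the functions of $Y$ which are localized in $\{t\leq0\}$ and lie in $L^q$ for all
$q<\infty$. Let $\theta F$ be the complex conjugate of the time reflection of $F$. Both
fields are reflection positive \cite{GJ87}, that is $\lb(\theta F)F\rb\geq0$ on
$\cD_Y$. Dividing out null vectors and completing gives a Hilbert space $\cF_Y$. By
the Markov property $F\to\cE_0F$ identifies $\cF_\phi$ with $\cF$.

Fix an even real function $\kappa\in C_c^\infty(-1,1)$ with $\kappa(0)=1$. For real
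$f,g\in C_c^\infty(I)$ put $w_g(x,t)=g(x)\kappa(t)$ and $u_g=1_{t<0}(1-\De)w_g$. Define
an operator on $\cD_Y$ by
\begin{equation}\label{what}
\big(W_Y(f,g)F\big)(Y)=e^{iY_0(f)}F(Y+w_g)
\exp\big(-Y(u_g)-\tfrac14\|w_g\|^2_{+1}\big).
\end{equation}

\begin{lem}\label{shift}
The $W_Y(f,g)$ induce unitary operators on $\cF_Y$ which satisfy (\ref{weyl}). For
$Y=\phi$ these are the operators $W(f,g)$.
\end{lem}

\pr The function $w_g$ is smooth with compact support inside $D_L$, so it is a
Cameron-Martin shift for both fields. Hence (\ref{what}) preserves $\cD_Y$. Since
$w_g$ is even in $t$ we have $\int w_gu_{g'}=\frac12(w_g,w_{g'})_{+1}$, and this gives
(\ref{weyl}).

The sum of $u_g$ and its reflection is $(1-\De)w_g$. Therefore
\begin{equation}
\big\lb(\theta W_YF)\,W_YF'\big\rb
=\Big\lb\big((\theta F)F'\big)(Y+w_g)\,
e^{-Y((1-\De)w_g)-\frac12\|w_g\|_{+1}^2}\Big\rb=\lb(\theta F)F'\rb
\end{equation}
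by the Cameron-Martin formula. So the induced operators are isometric, and by
(\ref{weyl}) they are invertible.

For $Y=\phi$ and $f=0$ the induced unitary sends $\Psi\in\cF$ to $\Psi(\phi_0+g)$
times the positive function $\cE_0W_\phi(0,g)1$. Unitarity forces this function to be
the square root of the Radon-Nikodym derivative. So the operator is $e^{i\pi(g)}$. \eop

Now let $G_\pm=\exp\big(-V(D_L\cap\{\pm t>0\})\big)$.

\begin{lem}\label{disc}
There is a linear map $S:\cA(I)\to\cH_L$ with $\|S\|\leq e^{CL^2}$ such that
\begin{equation}\label{Sdef}
\big(\cE_0(G_+\bar F_+),\ A\,\cE_0(G_-F_-)\big)=\lb(SA)F_+F_-\rb
\end{equation}
whenever $F_\pm$ is localized in $D'_L\cap\{\pm t\geq0\}$ and lies in all $L^q$,
$q<\infty$. For each $v\in\cH_L$ the functional $A\to(v,SA)$ is normal.
\end{lem}

\pr First let $A=\sum_kc_kW(f_k,g_k)$ be a finite sum, and define
\begin{equation}
SA=\sum_kc_k\ \cE_{D'_L}\big(G_+\,W_\phi(f_k,g_k)G_-\big).
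\end{equation}
The function in parentheses is localized in $D_L$, so $SA\in\cH_L$ by the Markov
property. The shifts $w_g$ do not affect $F_-$, so
$W_\phi(G_-F_-)=F_-W_\phi G_-$. Then (\ref{Sdef}) follows from lemma \ref{shift} and
the Markov property at $t=0$.

To estimate $SA$ we fix $h$ and integrate over $X$. Let $G^h_\pm(X)=G_\pm(X+h)$. For
almost every $h$ both $G_-^h$ and $\theta G_+^h$ are in $\cD_X$. Since $(1-\De)h=0$
and $\pa_tw_g=0$ at $t=0$, Green's identity in the lower half plane gives
$h(u_g)=(g,\eta)$. Hence
\begin{equation}
\begin{split}
\big(W_\phi(f,g)G_-\big)(X+h)
&=e^{i(f,h(\cdot,0))}\,e^{-(g,\eta)}\ W_X(f,g)G_-^h\\
&=e^{X_0(\eta)}\,e^{i(f,h(\cdot,0))}\ W_X(f,g)\big(e^{-X_0(\eta)}G_-^h\big).
\end{split}
\end{equation}
The last step has moved the real exponential out of the operator and into the vectors.
It follows that
\begin{equation}
(SA)(h)=\Big\lb e^{X_0(\eta)}G_+^h\ A^h\big(e^{-X_0(\eta)}G_-^h\big)\Big\rb_X,
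\qquad A^h=\sum_kc_k\,e^{i(f_k,h(\cdot,0))}W_X(f_k,g_k).
\end{equation}

The unitaries $e^{i(f,h(\cdot,0))}W_X(f,g)$ on $\cF_X$ satisfy (\ref{weyl}). By
Slawny's theorem \cite{Sla72} a linear combination of Weyl operators over a
nondegenerate symplectic space has the same norm in every representation. So
$\|A^h\|=\|A\|$. The norm of $\cF_X$ is at most the $L^2$ norm, and thus
\begin{equation}
|(SA)(h)|\leq\|A\|\ \big\lb e^{2X_0(\eta)}(G_+^h)^2\big\rb_X^{1/2}\,
\big\lb e^{-2X_0(\eta)}(G_-^h)^2\big\rb_X^{1/2}.
\end{equation}
Given $h$, the variable $X_0(\eta)$ is centered Gaussian with variance at most
$\frac12\|\eta\|^2$. Square, integrate over $h$, and use H\"older's inequality. With
lemmas \ref{stab} and \ref{harm} we get
\begin{equation}
\|SA\|_2\leq\|A\|\ \lb e^{16\|\eta\|^2}\rb^{1/4}\,\|G_+\|_8\|G_-\|_8
\leq e^{CL^2}\|A\|.
\end{equation}

It remains to extend $S$. The products $F_+F_-$ are total in $L^2(\Sigma_{D'_L})$,
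because functions in $C_c^\infty(\bbR^2\setminus D_L)$ are dense among the elements of
$H^{-1}$ supported in $D'_L$. By the Kaplansky density theorem any $A\in\cA(I)$ is the
strong limit of a net of finite sums $A_i$ with $\|A_i\|\leq\|A\|$. The vectors $SA_i$
are bounded, and by (\ref{Sdef}) they converge weakly. The limit $SA$ satisfies
(\ref{Sdef}), which determines it, and it obeys the same bound. The left side of
(\ref{Sdef}) is normal in $A$. Norm limits of normal functionals are normal, and this
gives the last assertion. \eop

\subsection{the annulus amplitude}

For $1\leq r<r'$ define $M_{r',r}:\cH_r\to\cH_{r'}$ by
\begin{equation}
M_{r',r}F=\cE_{\pa D_{r'}}\big(e^{-V(D_{r'}\setminus D_r)}F\big).
\end{equation}
By the Markov property $\cE_{\pa D_{r'}}$ can be replaced by $\cE_{D'_{r'}}$. This
gives the sewing relation
\begin{equation}\label{sew}
M_{r'',r'}M_{r',r}=M_{r'',r}.
\end{equation}
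We first work with $F\geq0$, for which these formulas always make sense. The next
lemma extends them to all of $\cH_r$.

\begin{lem}\label{hs}
With $\de=r'-r$ we have
$\log\|M_{r',r}\|_{HS}\leq Cr'(\de+\de^{-1})$.
\end{lem}

\pr Let $\mu_r,\mu_{r'}$ be the laws of the field on the two circles. By appendix
\ref{A} the joint law has a density $k$ with respect to $\mu_r\times\mu_{r'}$, and for
$a=(2-e^{-\de})^{1/2}$
\begin{equation}\label{kbound}
\lb k^a\rb=\int k^{1+a}\,d\mu_r\,d\mu_{r'}\leq e^{Cr'/\de}.
\end{equation}
Write $V=V(D_{r'}\setminus D_r)$, and let $v$ be the conditional expectation of
$e^{-V}$ given the field on both circles. Then $M_{r',r}$ has the kernel $kv$. By the
inequalities of Jensen and H\"older
\begin{equation}
\|M_{r',r}\|_{HS}^2=\lb kv^2\rb\leq\lb ke^{-2V}\rb
\leq\lb k^a\rb^{1/a}\ \|e^{-V}\|^2_{2a/(a-1)}.
\end{equation}
Now $a/(a-1)\leq4(1+\de^{-1})$, and the annulus meets at most $Cr'(1+\de)$ unit
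squares. Lemma \ref{stab} bounds the last factor by $\exp(Cr'(\de+\de^{-1}))$. \eop

Let $M=M_{2L,L}$, with singular values $s_1\geq s_2\geq\dots$

\begin{lem}\label{sing}
$s_n\leq\exp(CL^2-c\log^2n)$ for all $n\geq1$.
\end{lem}

\pr Cut the annulus into $j$ annuli of width $L/j$. By (\ref{sew}) and lemma \ref{hs}
we have $M=M_j\cdots M_1$ with $\log\|M_i\|_{HS}\leq C_1(L^2/j+j)$ for a constant
$C_1$. Horn's inequality, followed by the inequality between the geometric and
arithmetic means, gives
\begin{equation}
s_n\leq\prod_{i=1}^j\Big(\prod_{m=1}^ns_m(M_i)\Big)^{1/n}
\leq\prod_{i=1}^j\frac{\|M_i\|_{HS}}{\sqrt n}
\leq\exp\Big(C_1L^2+C_1j^2-\frac j2\log n\Big).
\end{equation}
Take $j$ to be the least positive integer with $j\geq(\log n)/(8C_1)$. \eop

\subsection{the strip amplitude}

Let $a,b\geq25$. Let $D$ be a closed subset of the rectangle $[-a,a]\times[-b,b]$ at
distance at least $25$ from its boundary, and let $J\supset[-a,a]$. For
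$F\in L^2(\Sigma_D)$ define an operator $T_J(F)$ on $\cF$ by
\begin{equation}\label{Tdef}
(\Psi',T_J(F)\Psi)=e^{2bE_J}\Big\lb\overline{\Psi'}^{\,(b)}\ F\
e^{-V((J\times[-b,b])\setminus D)}\ \Psi^{(-b)}\Big\rb.
\end{equation}
It is bounded, by H\"older's inequality with exponents $3/2$ and $3$ and lemmas
\ref{sep} and \ref{stab}. That bound depends on $J$, and we now remove the dependence.
The method of multiple reflections goes back to \cite{GRS72}.

\begin{lem}\label{strip}
$\|T_J(F)\|\leq e^{Cab}\|F\|_2$ for all $J\supset[-a,a]$.
\end{lem}

\pr Since $|T_J(F)\Psi|\leq T_J(|F|)|\Psi|$ we may assume $F\geq0$. Then $T=T_J(F)$
preserves positivity. For a bounded unit vector $\Psi$ the spectral theorem gives
\begin{equation}
\|T\Psi\|^{2N}\leq(\Psi,(T^*T)^N\Psi)\leq\|\Psi\|_\infty^2\ (1,(T^*T)^N1).
\end{equation}
Such vectors are dense in the unit sphere. So it suffices to prove
\begin{equation}\label{goal}
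(1,(T^*T)^N1)\leq\big(e^{Cab}\|F\|_2\big)^{2N}\qquad N\geq1.
\end{equation}

Put $\tau=4bN$. By the Markov property on horizontal lines
\begin{equation}
(1,(T^*T)^N1)=e^{\tau E_J}\Big\lb\prod_{k=1}^{2N}F_k\
e^{-V((J\times[0,\tau])\setminus\cup_kD_{(k)})}\Big\rb.
\end{equation}
Here $F_k$ and $D_{(k)}$ are time translates of $F$ and $D$, every second one being
reflected.

Next use the Markov property on the vertical lines $x=\pm a$. The interaction in
$\{\pm x\geq a\}$ is replaced by a function $\psi_\pm$ of the field on the line
$x=\pm a$. By the rotated form of (\ref{fkn}), $\psi_\pm$ is a copy of
$\exp(-l_\pm H_{[0,\tau]})1$, where $l_++l_-=|J|-2a$. Since $E_{[0,\tau]}\leq0$,
\begin{equation}
\|\psi_+\|_2\|\psi_-\|_2\leq e^{-(|J|-2a)E_{[0,\tau]}}\leq e^{-|J|E_{[0,\tau]}}.
\end{equation}
The two lines and the sets $D_{(k)}$ are at mutual distances at least $25$. The
remaining interaction lies in $[-a,a]\times[0,\tau]$. So lemmas \ref{sep} and
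\ref{stab} give
\begin{equation}
\begin{split}
(1,(T^*T)^N1)&\leq e^{\tau E_J}\,\Big\|\psi_+\psi_-\prod_kF_k\Big\|_{3/2}\,e^{Ca\tau}\\
&\leq e^{\tau E_J-|J|E_{[0,\tau]}}\ \|F\|_2^{2N}\,e^{Ca\tau}.
\end{split}
\end{equation}
By lemma \ref{energy} this implies (\ref{goal}). \eop

\subsection{sewing}

We now join the disc, the annulus, and the strip. In this subsection $T_J$ is defined
with $D=D_{2L}$ and $a=b=3L$.

\begin{thm}\label{factor}
Let $R\geq1$ and $J\supset[-3L,3L]$.
\begin{enumerate}
\item For $A\in\cA(I)$
\begin{equation}\label{fact}
e^{-3L\hat H_J}Ae^{-3L\hat H_J}=T_J(MSA).
\end{equation}
\item There are normal functionals $\la_1,\la_2,\dots$ on $\cA(I)$, independent of
$J$, with the following property. If $n\geq0$ and $\la_1(A)=\dots=\la_n(A)=0$, then
for $0<\beta\leq1$
\begin{equation}\label{gelfand}
\|e^{-\beta\hat H_J}Ae^{-\beta\hat H_J}\|
\leq\exp\Big(C\beta L-\frac{c\beta}L\log^2(n+1)\Big)\|A\|.
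\end{equation}
\end{enumerate}
\end{thm}

\pr Take bounded $\Psi,\Psi'\in\cF$ and put
\begin{equation}
F_+=e^{-V((J\times[0,b])\setminus D_L)}\,\overline{\Psi'}^{\,(b)},\qquad
F_-=e^{-V((J\times[-b,0])\setminus D_L)}\,\Psi^{(-b)}.
\end{equation}
By (\ref{fkn}) and (\ref{Sdef})
\begin{equation}
(\Psi',e^{-bH_J}Ae^{-bH_J}\Psi)=\lb(SA)F_+F_-\rb.
\end{equation}
Conditioning on $\Sigma_{D'_{2L}}$ replaces $(SA)\exp(-V(D_{2L}\setminus D_L))$ by
$MSA$. Comparison with (\ref{Tdef}) gives the first point.

For the second point let $e_k\in\cH_L$ be orthonormal eigenvectors of $M^*M$ with
eigenvalues $s_k^2$, and let $\la_k(A)=(e_k,SA)$. Neither $S$ nor $M$ involves $J$. If
the first $n$ of these functionals vanish on $A$, then
$\|MSA\|_2\leq s_{n+1}\|SA\|_2$. Lemmas \ref{disc}, \ref{sing}, and \ref{strip} give
\begin{equation}
\|e^{-3L\hat H_J}Ae^{-3L\hat H_J}\|\leq\exp\big(CL^2-c\log^2(n+1)\big)\|A\|.
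\end{equation}
Now apply the three lines theorem to $(\Psi',e^{-z\hat H_J}Ae^{-z\hat H_J}\Psi)$ on
$0\leq\mathrm{Re}\,z\leq3L$. Since $\hat H_J\geq0$ it yields
\begin{equation}
\|e^{-\beta\hat H_J}Ae^{-\beta\hat H_J}\|\leq
\|A\|^{1-\beta/3L}\ \|e^{-3L\hat H_J}Ae^{-3L\hat H_J}\|^{\beta/3L},
\end{equation}
and (\ref{gelfand}) follows. \eop

\re Interpolation in $\beta$ is a known device for nuclear maps \cite{BDL90}. Here it
lets us use hypercontractivity only at large distances. It also turns the factor
$e^{CL^2}$, which reflects the area of the disc, into $e^{C\beta L}$.

\section{Infinite volume}

\subsection{vacuum states}

Let $\om_n=\sum_Jc_{n,J}\,\om_J$ be a sequence as in section \ref{problem}.

\begin{lem}\label{limit}
Every such sequence has a subsequence which converges on all local algebras. If
$\om_n\to\om$ then $\om$ is locally normal, and there is a self-adjoint $H\geq0$ on
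$\cH$ with $e^{itH}\pi_\om(B)\Om=\pi_\om(\al_t(B))\Om$. For local $A,B,B'$ and
$\beta>0$
\begin{equation}\label{conv}
\begin{split}
&\big(\pi_\om(B')\Om,\ e^{-\beta H}\pi_\om(A)e^{-\beta H}\pi_\om(B)\Om\big)\\
&\qquad=\lim_{n\to\infty}\sum_Jc_{n,J}
\big(B'\Om_J,\ e^{-\beta\hat H_J}Ae^{-\beta\hat H_J}B\Om_J\big).
\end{split}
\end{equation}
\end{lem}

\pr Take the expectation of (\ref{fact}) in $\Om_J$. By lemma \ref{strip}, for
$n\geq3L$ there are vectors $v_n\in\cH_{2L}$, bounded in $n$, with
$\om_n(A)=(v_n,MSA)$ on $\cA(I)$. Weak compactness and a diagonal argument over
integer $R$ give a convergent subsequence. Any limit has the form $(v,MSA)$ on
$\cA(I)$, and so is normal there by lemma \ref{disc}.

By finite propagation speed $\om$ is invariant under $\al_t$. By local normality
$\om(B^*\al_t(B))$ is continuous in $t$, and so $H$ exists. This function is the
pointwise limit of $\sum_Jc_{n,J}(B\Om_J,e^{it\hat H_J}B\Om_J)$, which is the Fourier
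transform of a positive measure on $[0,\infty)$. By L\'evy's continuity theorem
$H\geq0$.

For $E\geq0$ we have $e^{-\beta E}=\int p(t)e^{itE}dt$, where
$p(t)=\beta/(\pi(\beta^2+t^2))$. So the sum in (\ref{conv}) equals
\begin{equation}
\int\!\!\int p(s)p(t)\sum_Jc_{n,J}\ \om_J\big(\al_s^J(B')^*A\,\al_t^J(B)\big)\,ds\,dt.
\end{equation}
For fixed $s,t$ and large $n$ the inner sum is $\om_n(\al_s(B')^*A\,\al_t(B))$.
Dominated convergence gives (\ref{conv}). \eop

\subsection{nuclearity}

\begin{thm}\label{main}
Let $P$ be any polynomial which is bounded below, and let $\om$ be any vacuum. Then
$\Pi_{\beta,I}$ and $\Theta_{\beta,I}$ are $p$-nuclear for every bounded interval $I$,
every $\beta>0$, and every $0<p\leq1$. If $I$ has length $2R\geq2$ and $\beta\leq1$,
then
\begin{equation}\label{upper}
\|\Theta_{\beta,I}\|_p^p\leq\|\Pi_{\beta,I}\|_p^p\leq\exp\Big(\frac{CR}{p\beta}\Big).
\end{equation}
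The constant depends only on $P$, and the functionals in the expansion can be taken
normal.
\end{thm}

\pr Suppose $\|e^{-\beta\hat H_J}Ae^{-\beta\hat H_J}\|\leq\epsilon$ for all
$J\supset[-3L,3L]$. By the Schwarz inequality the right side of (\ref{conv}) is at
most $\epsilon\,\om(B'^*B')^{1/2}\om(B^*B)^{1/2}$ in absolute value. Hence
$\|\Pi_{\beta,I}(A)\|\leq\epsilon$. The functionals $\la_k$ do not depend on $J$, so
the bound (\ref{gelfand}) holds also for $\Pi_{\beta,I}(A)$. Now lemma \ref{expand} in
appendix \ref{B} gives
\begin{equation}
\|\Pi_{\beta,I}\|_p^p\leq64\exp\Big(Cp\beta L+\frac{3L}{cp\beta}\Big),
\end{equation}
with functionals in the span of the $\la_k$. Since $L\leq(1+d)R$ this implies
(\ref{upper}). The norms can only decrease when $\beta$ increases or $I$ shrinks, and
this covers the remaining cases. \eop

Some authors state the condition with a bound for all $\beta$. That form follows when
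there is a gap, for instance at weak coupling \cite{GJS74}.

\begin{cor}
Suppose $H\geq m>0$ on the orthogonal complement of $\Om$. Then for each $I$ there is a
$\beta_0$ such that $\|\Theta_{\beta,I}\|_1\leq e^{\beta_0/\beta}$ for all $\beta>0$.
\end{cor}

\pr For $\beta\leq1$ use (\ref{upper}). For $\beta\geq1$ split off the rank one map
$A\to\om(A)\Om$ to get
$\|\Theta_{\beta,I}\|_1\leq1+e^{-m(\beta-1)}\|\Theta_{1,I}\|_1$. \eop

\subsection{a lower bound}

\begin{thm}\label{lower}
There are constants $c,\beta_1>0$, depending only on $P$, such that for every vacuum,
every interval $I$ of length $2R\geq2$, and every $\beta\leq\beta_1$
\begin{equation}
\|\Theta_{\beta,I}\|_1\geq\exp\Big(\frac{cR}\beta\Big).
\end{equation}
\end{thm}

\pr We produce many localized states which have moderate energy and span many
directions. Fix a real nonzero $f\in C_c^\infty(0,1)$. For $0<\de\leq1$ let $N$ be the
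integer part of $2R/\de$. Let $f_1,\dots,f_N$ be translates of $\de^{-1}f(x/\de)$ with
disjoint supports in $I$. For $y\in\{-1,1\}^N$ put
\begin{equation}
f_y=\sum_ky_kf_k,\qquad U_y=e^{i\phi_0(f_y)},\qquad \Psi_y=\pi_\om(U_y)\Om.
\end{equation}
Let Av be the average over $y$, and let $\rho=\mathrm{Av}\,(\Psi_y,\cdot)\Psi_y$.

First we bound the energy. The operators $U_y$ preserve the core
$D(H_0)\cap D(V_J)$, and on this core
\begin{equation}
U_y^*\hat H_JU_y+U_{-y}^*\hat H_JU_{-y}=2\hat H_J+\|f_y\|^2.
\end{equation}
Approximate $\Om_J$ by vectors in the core and use lower semicontinuity of the
quadratic form. The average energy of $U_y\Om_J$ is then at most
$E=N\|f\|^2/(2\de)$. By Jensen's inequality and (\ref{conv}) with $A=1$,
\begin{equation}
\mathrm{Av}\,(\Psi_y,e^{-\beta H}\Psi_y)\geq e^{-\beta E}.
\end{equation}
If $\Theta_{\beta,I}=\sum_i\ell_i(\cdot)v_i$, the left side is
\begin{equation}
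\sum_i\mathrm{Av}\ \ell_i(U_y)(\Psi_y,v_i)
\leq\sum_i\|\ell_i\|\,(v_i,\rho v_i)^{1/2}
\leq(\Tr\rho^2)^{1/4}\sum_i\|\ell_i\|\|v_i\|.
\end{equation}
Therefore
\begin{equation}\label{purity}
\|\Theta_{\beta,I}\|_1\geq e^{-\beta E}(\Tr\rho^2)^{-1/4}.
\end{equation}

Next we bound $\Tr\rho^2$. Let $m$ be the joint distribution of the $\phi_0(f_k)$ in
the state $\om$. Then
\begin{equation}
\Tr\rho^2=\int\!\!\int\prod_k\cos^2(q_k-q_k')\,dm(q)\,dm(q')\leq\sup_{q'}\om(F_{q'}),
\end{equation}
where $F_{q'}=\prod_k\cos^2(\phi_0(f_k)-q'_k)$. Apply lemma \ref{strip} with
$D=\bar I\times\{0\}$, $a=R+25$, and $b=25$. In this case
$T_J(F)=e^{-25\hat H_J}Fe^{-25\hat H_J}$, and we get
$\om(F_{q'})\leq e^{CR}\|F_{q'}\|_2$.

What is left is a free field computation. For $y\in\bbR^N$ the Schwarz inequality and
scaling give
\begin{equation}
\tfrac12(f_y,\nu^{-1}f_y)\geq\frac{\|f_y\|^3}{2\|\nu f_y\|}\geq\ga|y|^2,
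\qquad \ga=\frac{\|f\|^3}{2\|\nu f\|}.
\end{equation}
So under $\mu$ the vector $(\phi_0(f_k))$ has the law of $\sqrt\ga\,Z+Z'$, where $Z$ is
standard Gaussian and $Z'$ is independent of it. Integrating over $Z$ first, and using
$\cos^4\leq\cos^2$, we find
\begin{equation}
\|F_{q'}\|_2^2\leq\Big(\frac{1+e^{-2\ga}}2\Big)^N\equiv e^{-8\sigma N},
\end{equation}
with $\sigma>0$ depending only on $f$. Now (\ref{purity}) gives
\begin{equation}
\log\|\Theta_{\beta,I}\|_1\geq\sigma N-\frac{\beta N\|f\|^2}{2\de}-CR.
\end{equation}
Choose $\de=\beta\|f\|^2/\sigma$, which is at most $1$ for small $\beta$. Since
$N\geq R/\de$, the right side is at least $\sigma^2R/(2\|f\|^2\beta)-CR$. This proves
the theorem. \eop

\res
\begin{enumerate}
\item Theorem \ref{main} uses neither clustering nor uniqueness of the vacuum. It
therefore applies at critical points and where phases coexist. The bound passes to
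subrepresentations invariant under $H$, and so to each pure phase which occurs in
$\om$ with positive weight.
\item We have determined the order of $\log\|\Theta_{\beta,I}\|_1$, but not the
constant in front of $R/\beta$. We have not treated vacua selected by other boundary
conditions. The argument also does not reach $\phi^4_3$, where the interaction has no
local density with respect to the free measure.
\end{enumerate}

\appendix

\section{the free field on two circles}\label{A}

Here we prove (\ref{kbound}). Recall that $1\leq r<r'$, $\de=r'-r$, and
$a^2=2-e^{-\de}$.

The algebra $\Sigma_{\pa D_r}$ is generated by the real Fourier modes of the field on
the circle, which we index by $n\in\bbZ$. The covariance between points on the two
circles with angular difference $\vartheta$ is
$(2\pi)^{-1}\sum_nI_{|n|}(r)K_{|n|}(r')e^{in\vartheta}$, where $I_n,K_n$ are the
modified Bessel functions. So different modes are independent, and the $n$th modes on
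the two circles have a correlation $\rho_n$ given by
\begin{equation}
\rho_n^2=\frac{I_{|n|}(r)K_{|n|}(r')}{I_{|n|}(r')K_{|n|}(r)}.
\end{equation}
For $n\geq0$ the function $I_n(r)$ increases. The function $e^rK_n(r)$ decreases, since
$K_n(r)=\int_0^\infty e^{-r\cosh s}\cosh(ns)\,ds$. The function $r^nK_n(r)$ decreases,
since its derivative is $-r^nK_{n-1}(r)$. Hence
\begin{equation}
\rho_n^2\leq\min\big(e^{-\de},\ e^{-|n|\de/r'}\big).
\end{equation}
Comparing the sum with an integral we obtain
\begin{equation}\label{mutual}
-\sum_n\log(1-\rho_n^2)\leq\log(1+\de^{-1})
-2\int_0^\infty\log(1-e^{-s\de/r'})\,ds\leq\frac{Cr'}\de.
\end{equation}

Let $k_\rho$ be the density of a pair of standard Gaussians with correlation $\rho$,
relative to an independent pair. Diagonalizing the covariance shows that the integral
of $k_\rho^{1+a}$ against the independent pair is
\begin{equation}
(1-\rho^2)^{-a/2}(1-a^2\rho^2)^{-1/2}.
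\end{equation}
We have $a^2-1=1-e^{-\de}\leq1-\rho_n^2$, and so $1-a^2\rho_n^2\geq(1-\rho_n^2)^2$.
Since $a<2$, the integral for $\rho=\rho_n$ is at most $(1-\rho_n^2)^{-2}$. By
(\ref{mutual}) the partial products of $\prod_nk_{\rho_n}$ form a martingale which is
bounded in $L^{1+a}(\mu_r\times\mu_{r'})$. Its limit $k$ is the density of the joint
law, and it satisfies (\ref{kbound}).

\section{nuclear expansions}\label{B}

The following is a quantitative form of a standard argument with approximation
numbers \cite{Pie80}.

\begin{lem}\label{expand}
Let $\Pi:\cA\to\cB$ be a linear map of Banach spaces, and let $\la_1,\la_2,\dots$ be
bounded functionals on $\cA$. Let $\cN_n$ be the common kernel of $\la_1,\dots,\la_n$,
with $\cN_0=\cA$. Suppose that for some $u\geq0$, $s>0$ and all $n\geq0$
\begin{equation}
\|\Pi A\|\leq e^{u-s\log^2(n+1)}\|A\|\qquad A\in\cN_n.
\end{equation}
Then $\|\Pi\|_p^p\leq64\exp(pu+3/(ps))$ for $0<p\leq1$, with functionals in the linear
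span of the $\la_k$.
\end{lem}

\pr For $k\geq0$ let $n=2^k-1$ and $\epsilon_k=\exp(u-s(k\log2)^2)$. The quotient
$\cA/\cN_n$ has dimension at most $n$. By Auerbach's lemma it has a basis of unit
vectors whose dual functionals $\ell_i$ have norm one. These functionals lie in the
span of $\la_1,\dots,\la_n$. Lift the basis to vectors $A_i$ with $\|A_i\|\leq2$, and
put $Q_kA=\sum_i\ell_i(A)A_i$. Then $Q_0=0$, and $1-Q_k$ maps into $\cN_n$ with norm at
most $2^{k+1}$. Thus
\begin{equation}
\|\Pi-\Pi Q_k\|\leq2^{k+1}\epsilon_k,
\end{equation}
which tends to zero.

So $\Pi=\sum_{k\geq1}\Pi_k$, where $\Pi_k=\Pi(Q_k-Q_{k-1})$ has norm at most
$2^{k+2}\epsilon_{k-1}$. Since $\Pi_k$ vanishes on $\cN_{2^k-1}$ we have
$\Pi_k=\Pi_kQ_k=\sum_i\ell_i(\cdot)\,\Pi_kA_i$. There are fewer than $2^k$ terms, each
of norm at most $2^{k+3}\epsilon_{k-1}$. Therefore
\begin{equation}
\|\Pi\|_p^p\leq32\sum_{k\geq0}4^k\epsilon_k^p\leq64\sup_k8^k\epsilon_k^p
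\leq64\,e^{pu}\sup_{y\geq0}e^{3y-psy^2},
\end{equation}
and the last supremum is $\exp(9/(4ps))$. \eop

\end{document}
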